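# Embedding problems for finite group schemes over function fields, and two conjectures of Romagny–Tonini–Zhang

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be the function field of a curve over an algebraically closed field $k$ of characteristic $p>0$. We prove that every embedding problem for finite $k$-group schemes over $K$ has a proper solution. For étale groups this is the geometric Shafarevich conjecture, proved by Harbater and Pop. We also settle both conjectures of Romagny, Tonini and Zhang on the local Nori fundamental group. Their Neukirch–Uchida conjecture is false, and their local Abhyankar conjecture is true over every perfect field. The proofs work for all $p$ and use no classification of simple Lie algebras.

## 1. Introduction

Throughout, $k$ is a perfect field of characteristic $p>0$. Subgroups are closed subgroup schemes, and torsors and cohomology are fppf. A group scheme is *infinitesimal* if it is finite and connected.

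Let $G$ be a finite $k$-group scheme and $P$ a $G$-torsor over a field $K\supset k$. We say that $P$ *reduces* to a $k$-subgroup $H\subset G$ if it is induced from an $H$-torsor, that is, if $(P/H)(K)\ne\emptyset$. We call $P$ *minimal* if it reduces to no proper $k$-subgroup.

For constant $G$, minimal torsors are Galois field extensions with group $G$. For infinitesimal $G$, torsors correspond to homomorphisms $\pi^{L}(K/k)\to G$ from the pro-infinitesimal *local Nori fundamental group*, and minimal torsors correspond to surjections [RTZ].

Romagny, Tonini and Zhang proposed two conjectures in [RTZ].

**Conjecture I (Neukirch–Uchida type).** If $K,E$ are finitely generated, non-finite extensions of $k$ and $\pi^L(K/k)\simeq\pi^L(E/k)$, then $K\simeq E$ over $k$.

**Conjecture II (local Abhyankar conjecture).** Every infinitesimal $k$-group scheme is a quotient of $\pi^L(k(t)/k)$.

### Previous results

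Harbater [H] and Pop [P] proved that the absolute Galois group of the function field of a curve over an algebraically closed field is free profinite of infinite rank. For non-reduced groups, the best results I know are the following.

* Otabe realized the Frobenius kernels of split simply connected semisimple groups over $\mathbb A^1$ [O1]. For $k=\bar k$, he treated extensions with solvable kernel and determined the solvable infinitesimal groups occurring over any affine curve [O2].
* Otabe, Tonini and Zhang realized all non-abelian simple infinitesimal groups over $\mathbb A^1$ when $k=\bar k$ and $p>5$. They also realized some families for smaller $p$ and over other perfect fields [OTZ]. Their proof uses the classification of simple Lie algebras.
* These groups satisfy Conjecture II by [RTZ]. Towards Conjecture I, [RTZ] shows that an embedding $K\to E$ inducing an isomorphism on $\pi^L$ is an isomorphism.
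* Over an infinite perfect field, Bassan [B] realized every finite $G$ as the Nori fundamental group of a smooth projective variety. That variety depends on $G$ and has dimension at least $\dim\operatorname{Lie}G+2$.

### New results

**Theorem A.** *Let $k$ be algebraically closed and $K$ the function field of a curve over $k$. For every surjection $G\to Q$ of finite $k$-group schemes, every minimal $Q$-torsor over $K$ lifts to a minimal $G$-torsor.*

**Theorem B.** *Let $k$ be algebraically closed and countable, for example $\overline{\mathbb F}_p$. Then $\pi^L(K/k)\simeq\pi^L(k(t)/k)$ for the function field $K$ of every curve over $k$. Hence Conjecture I is false in every positive characteristic.*

**Theorem C.** *Conjecture II holds over every perfect field $k$. More generally:*

1. *If $K\supset k$ is any imperfect field, every infinitesimal $k$-group scheme is a quotient of $\pi^L(K/k)$.*
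2. *Let $G$ be a finite $k$-group scheme such that some $\pi_0(G)$-torsor over $k(t)$ is connected over $\bar k(t)$. Then there is a minimal $G$-torsor over $k(t)$ that remains minimal as a $G_{\bar k}$-torsor over $\bar k(t)$.*

Part (1) is optimal, since $\pi^L(K/k)=1$ when $K$ is perfect. Part (2) reduces the regular inverse Galois problem for finite group schemes to the étale case.

An *infinitesimal gerbe* over $K$ is a finitely presented algebraic $K$-stack $\mathcal G$ with $\mathcal G_{\bar K}\simeq BN$ for an infinitesimal $\bar K$-group scheme $N$. Its *order* is the order of $N$. Over a perfect field such a gerbe has a rational point [RTZ]. We need the imperfect case.

**Theorem D.** *For an infinite field $K$ of characteristic $p$, the following are equivalent.*

1. *Every infinitesimal gerbe over $K$ has a $K$-point.*
2. *$\operatorname{Br}(L)[p]=0$ for every finite separable extension $L/K$.*

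We do not control ramification, so we make no claim about Otabe's conjecture for a fixed affine curve.

### Method

The central idea comes from [OTZ, Theorem 3.9]. There one embeds $G$ in $\mathrm{GL}_d$ and pulls back the Frobenius torsor along a product of exponentials of generators of $\operatorname{Lie}G$. One checks that the structure group is exactly $G$ and then cuts down to one parameter. An arbitrary product can give too large a structure group. To prevent this, [OTZ] uses exponentials that normalize $G$, and finds them through the classification.

We build the product one factor at a time. If $g$ is the product so far, we take the next exponential from the **conjugate group $gGg^{-1}$**, which is defined over $K$. The structure group then stays inside $G$ with no normalizing condition. This turns weak solutions of embedding problems into proper ones (§2).

Weak solutions come from Cartan subalgebras (§3). That argument is modelled on the Chevalley–Grothendieck construction of maximal tori and on Springer's dévissage in non-abelian cohomology. When $k\neq\bar k$, Brauer obstructions remain. We remove them by rational base change, as in the unirationality problem for conic bundles, using additive polynomials (§5).

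We use the standard equivalence between group schemes of height at most one and restricted Lie algebras ([DG, II §7]; over a base, [SGA3, VII$_A$ §7]). Over a field, such a group has coordinate ring of the form $K[X_1,\dots,X_j]/(X_1^p,\dots,X_j^p)$. A homomorphism from it factors through a given subgroup as soon as its differential does.

## 2. Twisted products of exponentials

Fix a finite $k$-group scheme $G\subset\mathrm{GL}_d$ and a field $K\supset k$. Put $B=\bar K\otimes_K\bar K$. For an object $x$ over $\bar K$, write $x_1,x_2$ for its two pullbacks to $B$. For $g\in\mathrm{GL}_d(\bar K)$ set
$$c(g)=g_1^{-1}g_2\in \mathrm{GL}_d(B).$$

Call $g$ a *frame* if $c(g)\in G(B)$. By faithfully flat descent, this means that the image of $g$ in $\mathrm{GL}_d/G$ is a $K$-point. The fibre over that point is a $G$-torsor $P_g$ with descent cocycle $c(g)$. Let $M(g)$ be the smallest $k$-subgroup of $G$ through which $c(g)$ factors.

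**Lemma 2.1.**

(a) *Every $G$-torsor over $K$ is isomorphic to some $P_g$.*

(b) *If $N\subset G$ is normal and $c(g')\in N(B)c(g)$, then $P_{g'}/N\simeq P_g/N$.*

(c) *$P_g$ reduces to $M(g)$. If $H\subset G$ and $H(\bar k)=G(\bar k)$, then $P_g$ reduces to $H$ if and only if $M(g)\subset H$.*

(d) *If $M(g)$ normalizes $H\subset G$, then $gH_{\bar K}g^{-1}$ descends to a $K$-subgroup ${}^gH\subset\mathrm{GL}_{d,K}$.*

*Proof.* Part (a) is Hilbert's Theorem 90. In (b), the two quotient torsors have the same cocycle.

For (c), the point $gH$ of $P_g/H$ is $K$-rational exactly when $c(g)\in H(B)$. If $H(\bar k)=G(\bar k)$, it is the only $\bar K$-point of $P_g/H$.

Part (d) follows by descent from $g_2H_Bg_2^{-1}=g_1c(g)H_Bc(g)^{-1}g_1^{-1}=g_1H_Bg_1^{-1}$. ∎

Put $R=K[s]_{(s)}$. A matrix is *semisimple* if it is diagonalizable over $\bar K$.

**Lemma 2.2 (exponentials).** *Let $N\subset\mathrm{GL}_{d,K}$ be a $K$-subgroup, and let $y\in\operatorname{Lie}N$ be nilpotent or semisimple. There is $\delta(s)\in\mathrm{GL}_d(R)$ such that*
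$$\delta(s)\equiv1+sy\pmod{s^2},\qquad \delta(s)^{-1}\delta(s+\varepsilon)\in N\bigl(R[\varepsilon]/(\varepsilon^p)\bigr).$$

*Proof.* We may assume $y\ne0$.

Suppose $y$ is nilpotent, and let $m$ be minimal with $y^{p^m}=0$. Let $e_p$ be the Artin–Hasse exponential and $W_m$ the group of Witt vectors of length $m$. By [OTZ, Theorem 3.1], which is deduced there from a theorem of Proud, the map
$$f_y:W_m\to\mathrm{GL}_d,\qquad (a_0,\dots,a_{m-1})\mapsto\prod_i e_p(a_iy^{p^i})$$
is a homomorphism, and the image of its differential is spanned by the $y^{p^i}$. Hence $f_y$ maps the Frobenius kernel of $W_m$ into $N$.

Take $\delta(s)=e_p(sy)=f_y([s])$, where $[s]=(s,0,\dots,0)$. This works because Frobenius kills $[s+\varepsilon]-[s]$.

Suppose $y$ is semisimple. Then $E=K[y]$ is an étale algebra, and its unit group is a torus $T\subset\mathrm{GL}_{d,K}$. Choose a finite Galois extension $L/K$ with $E\otimes L\simeq L^r$.

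The subspace $(E\cap\operatorname{Lie}N)\otimes L$ of $L^r$ is stable under coordinatewise $p$-th powers. Its reduced echelon basis $(e_j)$ is unique, so it is fixed by this operation. Thus $e_j\in\mathbb F_p^r$. Lifting $e_j$ to $\mathbb Z^r$ gives a cocharacter $\lambda_j$ of $T_L$ with $d\lambda_j(1)=e_j$, and $\lambda_j(\mu_p)\subset N_L$.

Write $y=\sum b_je_j$ with $b_j\in L$, choose $\theta\in L$ of trace $1$, and put
$$\delta(s)=\prod_{\sigma\in\operatorname{Gal}(L/K)}\sigma\Bigl(\prod_j\lambda_j(1+\theta b_js)\Bigr)\in T(R).$$
Its derivative at $0$ is $\sum_\sigma\sigma(\theta y)=y$. The second property holds because $T$ is commutative and $(1+b(s+\varepsilon))/(1+bs)$ lies in $\mu_p$ for every $b\in L$. ∎

The following Kronecker substitution replaces the Bertini step of [OTZ].

**Lemma 2.3.** *Suppose $K/k$ is not algebraic, and let $V\subset K$ be a finite-dimensional $k$-subspace. There is $a\in K$ that is not a root of any nonzero polynomial with coefficients in $V$.*

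*Proof.* Take $t\in K$ transcendental over $k$. Extend the $t$-adic valuation of $k(t)$ to a valuation $v:K^\times\to\mathbb Q$. Elements with distinct values are linearly independent over $k$, so $v(V\setminus0)$ is finite.

Let $n$ be a positive integer exceeding all differences of these values, and put $a=t^n$. The nonzero terms of any sum $\sum b_ia^i$ with $b_i\in V$ then have distinct valuations. ∎

**Proposition 2.4.** *Let $K$ be imperfect. Let $N\subset G$ be infinitesimal and minimal among the nontrivial normal subgroups of $G$. Let $P$ be a $G$-torsor over $K$ such that the $G/N$-torsor $P/N$ is minimal. Then there is a minimal $G$-torsor $P'$ with $P'/N\simeq P/N$.*

*Proof.* The Frobenius kernel of $N$ is nontrivial and normal in $G$, so $N$ has height one.

Among the frames $g$ with $P_g/N\simeq P/N$, choose one for which $H=M(g)$ has the largest order. It suffices to show that $H=G$. Indeed, if $P_g$ reduces to $H'$, then $H'N=G$ because $P/N$ is minimal. So $H'(\bar k)=G(\bar k)$, and Lemma 2.1(c) gives $H\subset H'$.

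Assume $H\neq G$. Since $HN=G$, we have $N\not\subset H$. Hence $\mathfrak n=\operatorname{Lie}N$ is not contained in $\mathfrak h=\operatorname{Lie}H$.

*Step 1: there is a nilpotent or semisimple $y\in\operatorname{Lie}({}^gN)$ outside $\operatorname{Lie}({}^gH)$.*

Fix a power $q\ge d$ of $p$. The $q$-th power of any $d\times d$ matrix is semisimple. Let $S\subset\mathfrak n$ be the smallest subspace through which the morphism of affine spaces $\mathfrak n\to\mathfrak n$, $x\mapsto x^q$, factors. The annihilator of $S$ is the kernel of the $G$-linear pullback map $\mathfrak n^*\to\operatorname{Sym}^q(\mathfrak n^*)$. Thus $S$ is $G$-stable, and its formation commutes with field extension.

If $S=0$, every element of $\operatorname{Lie}({}^gN)$ is nilpotent, and we take any $y$ in it outside $\operatorname{Lie}({}^gH)$.

If $S\ne0$, the restricted subalgebra generated by $S$ is $G$-stable. It defines a nontrivial normal subgroup of $G$ inside $N$, so it equals $\mathfrak n$. Hence $S\not\subset\mathfrak h$. As $K$ is infinite, the elements $x^q$ with $x\in\operatorname{Lie}({}^gN)$ span $gS_{\bar K}g^{-1}$ over $\bar K$. One of them is the required $y$.

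*Step 2: multiply by one more exponential.*

Apply Lemma 2.2 to ${}^gN$ and $y$ to obtain $\delta$. Choose $\tau\in\bar K\setminus K$ with $\tau^p\in K$, and put
$$g(s)=\delta(s\tau)\,g\in\mathrm{GL}_d(\bar K\otimes_KR).$$
Its cocycle $c(s)=g(s)_1^{-1}g(s)_2$ is
$$c(s)=g_1^{-1}\bigl[\delta(s\tau_1)^{-1}\delta(s\tau_2)\bigr]g_1\cdot c(g).\tag{1}$$
Since $(s\tau_2-s\tau_1)^p=0$, the bracket is a point of ${}^gN$. Therefore
$$c(s)\in N(B\otimes_KR)\,c(g)\subset G(B\otimes_KR).\tag{2}$$

Let $H^+$ be the smallest $k$-subgroup of $G$ through which $c(s)$ factors. Setting $s=0$ shows that $H\subset H^+$. By (1),
$$c(s)c(g)^{-1}\equiv1+s(\tau_2-\tau_1)(g^{-1}yg)_1\pmod{s^2}.$$
If $H^+=H$, it follows that $(\tau_2-\tau_1)(g^{-1}yg)_1\in\mathfrak h\otimes_kB$.

By the choice of $y$, some $k$-linear form $\lambda$ on $\mathfrak{gl}_d$ vanishes on $\mathfrak h$ and has $\lambda(g^{-1}yg)\in\bar K^\times$. Applying $\lambda$ would give $\tau_1=\tau_2$, which is false because $\tau\notin K$. So $H\subsetneq H^+$.

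*Step 3: specialize $s$.*

The point $c(s)$ is a $k$-algebra map $\varphi:k[G]\to B\otimes_KR$. As $k[G]$ is finite-dimensional, there is $f\in K[s]$ with $f(0)\ne0$ such that
$$g(s)\in\mathrm{GL}_d(\bar K[s,1/f])\quad\text{and}\quad f\varphi(k[G])\subset B[s].$$
Expand the elements of $f\varphi(k[G])$ in a $K$-basis of $B$. The coefficients of the resulting polynomials in $K[s]$, together with those of $f$, lie in a finite-dimensional $k$-subspace $V\subset K$.

Since $K$ is imperfect, it is not algebraic over $k$. Choose $a$ as in Lemma 2.3. Then $f(a)\ne0$, and the specialization $k[G]\to B$ of $\varphi$ at $s=a$ has the same kernel as $\varphi$.

Thus $g(a)$ is a frame with $M(g(a))=H^+$. By (2) and Lemma 2.1(b), $P_{g(a)}/N\simeq P/N$. This contradicts the choice of $g$. ∎

## 3. Infinitesimal gerbes

**Lemma 3.1.** *Let $K$ be infinite and let $\mathcal G$ be an infinitesimal gerbe with $\mathcal G_{\bar K}\simeq BN$. Suppose that $N$ has height one and that $\mathfrak n=\operatorname{Lie}N$ is not a nilpotent Lie algebra. Then there is a $K$-morphism $\mathcal G'\to\mathcal G$ from an infinitesimal gerbe of smaller order.*

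*Proof.* Let $r$ be the largest integer such that $T^r$ divides the characteristic polynomial of $\operatorname{ad}x$ for all $x\in\mathfrak n$. For a $\bar K$-algebra $A$ and $x\in\mathfrak n\otimes A$, write this polynomial as $T^rq_x(T)$. Call $x$ *regular* if $q_x(0)$ is a unit. In that case Cayley–Hamilton gives
$$\mathfrak n\otimes A=\mathfrak c(x)\oplus\ker q_x(\operatorname{ad}x),\qquad\mathfrak c(x):=\ker(\operatorname{ad}x)^r.$$
The summand $\mathfrak c(x)$ has rank $r$ and commutes with base change. For $A=\bar K$ it is a Cartan subalgebra, and in particular nilpotent [J, Ch. III, Theorem 1].

Let $\mathcal V\to\mathcal G$ be the Lie algebra of the inertia group, viewed as a vector bundle. Thus $\mathcal V_{\bar K}=[\mathfrak n/N]$. The construction above is canonical, so it defines a morphism over $\mathcal G$
$$\mathfrak c:\mathcal V^{\rm reg}\to\operatorname{Gr}(r,\mathcal V).$$

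Since $N$ has height one, it acts trivially on the Frobenius twist $\mathfrak n^{(p)}$. Hence $\mathcal V^{(p)}$ is the pullback of the $K$-vector space $V_0=H^0(\mathcal G,\mathcal V^{(p)})$. Relative Frobenius therefore gives a $K$-morphism $\Phi:\mathcal V\to V_0$. Over $\bar K$ it is induced by $\mathfrak n\to\mathfrak n^{(p)}$.

As $K$ is infinite, we can choose $v\in V_0(K)$ whose unique preimage $x\in\mathfrak n$ is regular. Put $\mathcal Z=\Phi^{-1}(v)\subset\mathcal V^{\rm reg}$. Write $\alpha(W)$ for the Frobenius kernel of a vector group $W$. Then
$$\mathcal Z_{\bar K}=[(x+\alpha(\mathfrak n))/N].$$
Let $\mathcal G'$ be the schematic image of $\mathcal Z$ in $\operatorname{Gr}(r,\mathcal V)$. Its formation commutes with flat base change, so we may compute it after pulling back along $\operatorname{Spec}\bar K\to\mathcal G$.

Put $\mathfrak c_0=\mathfrak c(x)$ and consider
$$m:N\times\alpha(\mathfrak c_0)\to x+\alpha(\mathfrak n),\qquad(a,w)\mapsto\operatorname{Ad}(a)(x+w).$$
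Its differential $(z,w)\mapsto[z,x]+w$ is surjective, because $\mathfrak n=[\mathfrak n,x]+\mathfrak c_0$. So the coordinates of the target pull back to part of a minimal generating set $Y_1,\dots,Y_j$ of the maximal ideal of the source. Both coordinate rings are polynomial rings truncated at $p$-th powers. By a dimension count, the ring of the source is $\bar K[Y_1,\dots,Y_j]/(Y_i^p)$. Hence $m$ is faithfully flat.

Let $w\in\alpha(\mathfrak c_0)(A)$. The algebra $\mathfrak c_0$ is nilpotent of dimension $r$ and contains $x$, so $(\operatorname{ad}(x+w))^r$ kills $\mathfrak c_0\otimes A$. Comparing ranks of direct summands gives $\mathfrak c(x+w)=\mathfrak c_0\otimes A$. Therefore
$$\mathfrak c(m(a,w))=\operatorname{Ad}(a)\,\mathfrak c_0 .$$
Since $m$ is faithfully flat, the schematic image of $x+\alpha(\mathfrak n)$ is the orbit $N/N'$, where $N'$ is the stabilizer of $\mathfrak c_0$. Thus $\mathcal G'_{\bar K}\simeq[(N/N')/N]\simeq BN'$.

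If $N'=N$, then $\mathfrak c_0$ is an ideal containing $x$. Then $\operatorname{ad}x$ is nilpotent on $\mathfrak n$, so $\mathfrak n=\mathfrak c_0$ is nilpotent, contrary to hypothesis. Hence $\mathcal G'$ has smaller order. ∎

Now suppose we are given a class of infinite fields of characteristic $p$, and a class of finite separable extensions between them, called *admissible*. We assume that trivial extensions and finite towers of admissible extensions are admissible. We also assume:

$(*)$ For every $K$ in the class, every finite étale $K$-algebra $L$ and every $\beta\in\operatorname{Br}(L)[p]$, there is an admissible $K'/K$ such that $\beta$ vanishes over $L\otimes_KK'$.

**Proposition 3.2.** *Every infinitesimal gerbe over a field $K$ in the class has a point over an admissible extension of $K$.*

*Proof.* We use induction on the order, the case of order $1$ being trivial. Write $\mathcal G_{\bar K}\simeq BN$.

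Suppose first that the inertia group $I$ of $\mathcal G$ has a closed subgroup $J$ with $1\ne J\ne I$. It is flat over $\mathcal G$, as one checks on the cover $\operatorname{Spec}\bar K\to\mathcal G$. Rigidification [AOV, Theorem A.1] gives a morphism $\mathcal G\to\mathcal G''$ that becomes $BN\to B(N/J_{\bar K})$ over $\bar K$. By induction, $\mathcal G''$ has a point over an admissible extension $K'$. The fibre over that point is an infinitesimal gerbe over $K'$ of smaller order, and we apply induction again.

Taking for $J$ the Frobenius kernel, we reduce to $N$ of height one. If $\mathfrak n$ is not nilpotent, we use Lemma 3.1 and induction. If $\mathfrak n$ is nilpotent and non-abelian, the centre of $\operatorname{Lie}I$ is a nonzero proper restricted subbundle, and it defines a subgroup $J$ as above.

It remains to treat commutative $N$ of height one. Then $\mathcal G$ is banded by a commutative $K$-group scheme $A$ of height one, and we must kill its class $\xi\in H^2(K,A)$.

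There is a subgroup $A_m\subset A$ of multiplicative type with unipotent quotient [DG, IV §3, 1.1]. The quotient is an iterated extension of copies of $\alpha_p$, and $H^2(K,\alpha_p)=0$. So $\xi$ comes from $H^2(K,A_m)$, and we may assume $A=A_m$.

The character group of $A$ is an $\mathbb F_p$-representation of a finite Galois group. Let $L$ be the fixed field of a Sylow $p$-subgroup. Then $[L:K]$ is prime to $p$, and $A_L$ is an iterated extension of copies of $\mu_p$.

For a finite product of fields we have $H^2(-,\mu_p)=\operatorname{Br}(-)[p]$. Applying $(*)$ once for each copy of $\mu_p$ gives an admissible $K'/K$ such that $\xi$ vanishes over $L\otimes_KK'$. Corestriction gives $[L:K]\,\xi_{K'}=0$. Since also $p\,\xi_{K'}=0$, we get $\xi_{K'}=0$. ∎

**Proof of Theorem D.** For (2)⇒(1), apply Proposition 3.2 to the class $\{K\}$, with only the trivial extension admissible. For (1)⇒(2), note that
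$$\operatorname{Br}(L)[p]=H^2(K,\operatorname{Res}_{L/K}\mu_p)$$
classifies gerbes banded by an infinitesimal group. ∎

## 4. Proofs of Theorems A and B

**Theorem 4.1.** *Let $K\supset k$ be an imperfect field with $\operatorname{Br}(L)[p]=0$ for all finite separable $L/K$. Let $G\to Q$ be a surjection of finite $k$-group schemes with infinitesimal kernel. Then every minimal $Q$-torsor over $K$ lifts to a minimal $G$-torsor.*

*Proof.* We use induction on the order of the kernel. If the kernel is nontrivial, choose a minimal nontrivial normal subgroup $N$ of $G$ inside it. By induction, the given torsor lifts to a minimal $G/N$-torsor $\bar P$.

The stack $\operatorname{Spec}K\times_{B(G/N)}BG$ of lifts of $\bar P$ is an infinitesimal gerbe. By Theorem D, a lift exists. By Proposition 2.4, a minimal lift exists. ∎

**Proof of Theorem A.** By Tsen's theorem, $K$ satisfies the hypotheses of Theorem 4.1. Let $N$ be the kernel of $G\to Q$. Factoring through $G/(N\cap G^0)$, we reduce to the case where $N$ is étale. Then $G^0\simeq Q^0$ and
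$$G\simeq Q\times_{\pi_0(Q)}\pi_0(G).$$

Let $\bar P$ be a minimal $Q$-torsor. The torsor $\bar P/Q^0$ is minimal, so it is given by a surjection $\operatorname{Gal}(K^{\rm sep}/K)\to\pi_0(Q)$. By the Harbater–Pop theorem, this lifts to a surjection onto $\pi_0(G)$. Let $P_0$ be the corresponding torsor.

Then $P=\bar P\times_{\bar P/Q^0}P_0$ is a $G$-torsor lifting $\bar P$. If $P$ reduces to $H$, then $H$ surjects onto both $Q$ and $\pi_0(G)$. The first surjection maps $H^0$ onto $Q^0$, so $H^0=G^0$. The second then gives $H=G$. ∎

**Proof of Theorem B.** We use Iwasawa's back-and-forth argument. Put $\Pi=\pi^L(K/k)$ and $\Pi'=\pi^L(k(t)/k)$. All the fields involved are countable, so there are only countably many finite group schemes and torsors up to isomorphism. We can therefore enumerate the finite quotients $(\Pi_i)_{i\ge0}$ of $\Pi$ and $(\Pi'_i)_{i\ge0}$ of $\Pi'$.

We construct a tower of infinitesimal groups $\cdots\to Q_1\to Q_0=1$ with compatible surjections $\Pi\to Q_j\leftarrow\Pi'$.

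For $j=2i$, let $Q_{j+1}$ be the image of $\Pi$ in $Q_j\times\Pi_i$. By Theorem 4.1, the map $\Pi'\to Q_j$ lifts to a surjection onto $Q_{j+1}$. For $j=2i+1$, do the same with the roles of $\Pi$ and $\Pi'$ exchanged.

The $Q_j$ are cofinal among the finite quotients of both groups. Hence $\Pi\simeq\varprojlim Q_j\simeq\Pi'$. Taking for $K$ the function field of an elliptic curve contradicts Conjecture I. ∎

## 5. Splitting Brauer classes by additive polynomials

Again let $k$ be any perfect field. Call an extension of rational function fields $k(u)/K$ *additive* if $K=k(\ell(u))$ for a separable additive polynomial $\ell\in k[u]$. From now on, *admissible* extensions are finite towers of additive extensions. The generator may be changed at each stage.

**Proposition 5.1.** *Condition $(*)$ holds for rational function fields in one variable over $k$.*

Let $L$ be a finite étale $k(t)$-algebra. Let $X$ be the corresponding smooth projective curve, which may be disconnected. Put $\Omega_L=\Omega^1_{L/k}$, and let $C$ be the Cartier operator on it.

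The operator $C$ is additive and satisfies $C(f^p\omega)=fC(\omega)$. At a closed point with uniformizer $z$, it is given by
$$C\Bigl(\sum a_iz^i\frac{dz}z\Bigr)=\sum a_{pi}^{1/p}z^i\frac{dz}z.\tag{3}$$
By Cartier's theorem, the forms fixed by $C$ are exactly the forms $df/f$.

There is a standard isomorphism, compatible with finite étale extension of $L$:
$$\operatorname{Br}(L)[p]\simeq\Omega_L/(1-C)\Omega_L .\tag{4}$$
For a field $L$ with separable closure $L_s$, it follows by taking Galois cohomology of
$$0\to L_s^\times/L_s^{\times p}\xrightarrow{d\log}\Omega_{L_s}\xrightarrow{1-C}\Omega_{L_s}\to0;$$
see [GS, §9.2]. We write $\equiv$ for congruence modulo $(1-C)\Omega_L$.

**Lemma 5.2.** *Let $\omega\in\Omega_L$ be regular at the zeros of $t$. There is a separable additive $\ell\in k[u]$ such that, with $t=\ell(u)$ and $L'=L\otimes_{k(t)}k(u)$, we have $\omega\in(1-C)\Omega_{L'}$.*

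*Proof.* Put $\gamma=\dim_kH^0(X,\Omega^1_X)$ and $q=p^\gamma$.

*Step 1: $\omega\equiv t^q\nu$ for a form $\nu$ with at most simple poles.*

Replace $\omega$ by $C^n\omega$ for large $n$. By (3), we may then assume that $\omega$ has at most simple poles and is still regular at the zeros of $t$.

At each zero $x$ of $t$, write $\omega=w\,dz/z$ with $w\in z\,k(x)[[z]]$. The formal differential
$$\theta_x=-(w^p+w^{p^2}+\cdots)\frac{dz}z$$
is regular and satisfies $(1-C)\theta_x=\omega$.

Let $Z$ be a large multiple of the zero divisor of $t$. Choose a reduced effective divisor $D$, disjoint from $Z$, whose degree exceeds that of $Z$ on every component of $X$. Serre duality gives $H^1(X,\Omega^1_X(D-Z))=0$. So some $\theta\in H^0(X,\Omega^1_X(D))$ agrees with all the $\theta_x$ along $Z$.

The form $\omega-(1-C)\theta$ has at most simple poles. At $x$ it equals $(1-C)(\theta_x-\theta)$. By (3), it vanishes there to order at least $q\operatorname{ord}_x(t)$ once $Z$ is large enough. Take $\nu=t^{-q}(\omega-(1-C)\theta)$.

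It follows that
$$\omega\equiv C^\gamma(t^q\nu)=t\eta,\qquad\text{where }\eta=C^\gamma\nu.$$

*Step 2: $\eta$ is a $\bar k$-linear combination of logarithmic forms.*

Let $D'$ be a reduced divisor containing the poles of $\nu$. The finite-dimensional space $U=H^0(X_{\bar k},\Omega^1(D'))$ is stable under the $p^{-1}$-linear operator $C$. Hence $U=U_s\oplus U_n$, where $U_s$ has a basis fixed by $C$ and $C$ is nilpotent on $U_n$.

By (3), forms in $U_n$ have zero residues, so they are regular. Thus $\dim U_n\le\gamma$ and $C^\gamma U_n=0$. So $\eta\in U_s$. For some finite Galois extension $k'/k$ we can therefore write
$$\eta=\sum_ia_i\frac{df_i}{f_i},\qquad a_i\in k',\quad f_i\in(L\otimes_kk')^\times.$$
Choose $e\in k'$ of trace $1$ and put $b_i=ea_i$. Then $\eta=\operatorname{Tr}_{k'/k}\sum_ib_i\,df_i/f_i$.

*Step 3: choice of $\ell$.*

For $m$ large, linear algebra over $k$ gives $d_0,\dots,d_m\in k$, not all zero, such that
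$$\sum_{j=0}^md_j\,b_i^{1/p^j}=0\quad\text{for all }i.$$
If $d_{j_0}$ is the first nonzero coefficient, raise these equations to the power $p^{j_0}$ and reindex. We may thus assume $d_0\ne0$.

The polynomial $\ell(u)=\sum_j(d_ju)^{p^j}$ is then separable and additive. Modulo the additive group $\{h^p-h:h\in k'[u]\}$, the polynomial
$$b_i\ell(u)=\sum_j\bigl(d_jb_i^{1/p^j}u\bigr)^{p^j}$$
is congruent to $\sum_jd_jb_i^{1/p^j}u=0$. So $b_i\ell(u)=h_i^p-h_i$ for some $h_i\in k'[u]$. With $t=\ell(u)$ we obtain
$$t\eta=\operatorname{Tr}_{k'/k}\sum_i(h_i^p-h_i)\frac{df_i}{f_i}=(1-C)\operatorname{Tr}_{k'/k}\sum_ih_i^p\frac{df_i}{f_i}.\qquad∎$$

*Proof of Proposition 5.1.* By (4), represent the Brauer class by a form $\omega$. By weak approximation, write $\omega=\omega_1+\omega_2$, with $\omega_1$ regular at the zeros of $t$ and $\omega_2$ regular at the poles of $t$.

Lemma 5.2 kills the class of $\omega_1$ by a substitution $t=\ell(u)$. The pullback of $\omega_2$ is regular at the zeros of $1/u$. A second application of the lemma, with generator $1/u$, kills its class too. ∎

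## 6. Proof of Theorem C

**Lemma 6.1.** *Let $P$ be a minimal $G$-torsor over $K$. Let $K'/K$ be a separable field extension over which $P/G^0$ is connected. Then $P_{K'}$ is minimal.*

*Proof.* Suppose $P_{K'}$ reduces to a $k$-subgroup $H$. By connectedness, $H$ surjects onto $\pi_0(G)$. So the finite $K$-scheme $P/H$ has exactly one geometric point. Its residue field is purely inseparable over $K$ and embeds in $K'$, so it equals $K$. Thus $P$ reduces to $H$, and $H=G$. ∎

We must also keep the étale part connected under admissible extensions. Let $\Gamma$ be a finite étale $k$-group scheme. Call a $\Gamma$-torsor over $k(t)$ *spread* if:

* it is connected over $\bar k(t)$, and
* for every $b\in\mathbb P^1(\bar k)$, the inertia groups above the points different from $b$ generate $\Gamma(\bar k)$.

**Lemma 6.2.**

(a) *A spread torsor remains spread over every admissible extension.*

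(b) *If some $\Gamma$-torsor over $k(t)$ is connected over $\bar k(t)$, then a spread one exists.*

*Proof.* (a) Consider $t=\ell(u)$, where we may assume $\deg\ell>1$. Let $F/\bar k(t)$ be the Galois extension defined by the torsor. The extension $\bar k(u)/\bar k(t)$ is Galois and unramified away from $\infty$. The inertia groups above finite points generate $\Gamma(\bar k)$ and act trivially on $F\cap\bar k(u)$. So this intersection is $\bar k(t)$, and connectedness is preserved.

Each finite point has at least two preimages, and each preimage has the same inertia groups as the point. So the pullback is spread.

(b) Choose $m>1$ prime to $p\,|\Gamma|$, and make the successive substitutions
$$t=u^m,\qquad u-1=v^m,\qquad v/(v-1)=w^m.$$
Each step is geometrically cyclic of degree prime to $|\Gamma|$. It therefore preserves connectedness, and the inertia groups above any point equal those above its image.

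Every point of the $t$-line has at least two preimages on the $w$-line. This comes from the first step if $t\ne0,\infty$, from the second if $t=0$, and from the third if $t=\infty$. The inertia groups together generate $\Gamma(\bar k)$, because $\mathbb P^1_{\bar k}$ is simply connected. So the pullback to $k(w)$ is spread. ∎

**Proof of Theorem C(2).** We show by induction on the order of $G^0$ that there is a minimal $G$-torsor $P$ over a rational function field such that $P/G^0$ is spread. For $G^0=1$ this is Lemma 6.2(b), since a connected étale torsor is minimal.

If $G^0\ne1$, choose a minimal nontrivial normal subgroup $N$ of $G$ inside $G^0$. By induction there is a minimal $G/N$-torsor $\bar P$ over $K=k(t)$ whose étale quotient is spread.

By Propositions 3.2 and 5.1, the gerbe of lifts of $\bar P$ has a point over an admissible extension $K'$. This is again a rational function field over $k$. By Lemmas 6.2(a) and 6.1, the torsor $\bar P_{K'}$ is minimal and its étale quotient is spread. Proposition 2.4 gives a minimal $G$-torsor lifting it. This completes the induction.

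Rename the final field $k(t)$, and consider the $\bar k$-subgroups of $G_{\bar k}$ to which $P_{\bar k(t)}$ reduces. By connectedness, each contains $G(\bar k)$. By Lemma 2.1(c) applied over $\bar k$, there is a smallest one. It is Galois-stable, so it descends to a $k$-subgroup of $G$. By Lemma 6.1 applied to $\bar k(t)/k(t)$, that subgroup is $G$. ∎

**Proof of Theorem C(1).** Let $G$ be infinitesimal. The hypothesis of part (2) holds trivially, so there is a minimal $G$-torsor over $k(t)$. This is Conjecture II.

If $K\supset k$ is imperfect, choose $t\in K\setminus K^p$. Then $t$ is transcendental over $k$. The field $K$ is linearly disjoint from $k(t)^{1/p}=k(t^{1/p})$ over $k(t)$, so $K/k(t)$ is separable. By Lemma 6.1, the torsor remains minimal over $K$. ∎
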